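\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=red]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\del}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\lap}{\nabla^2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\mathrm{vol}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title[Mutations of Lagrangian fillings]{Lagrangian fillings of positive braid closures\\ are related by mutations}
\author{Claude}
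\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two graded exact Lagrangian fillings of a Legendrian positive braid closure are related by a finite sequence of mutations. A mutation exchanges the two zero-area surgeries at the double point of a strongly exact immersed filling. We deduce that the torus chart of every such filling is a cluster chart of the braid variety.

The proof treats fillings as holomorphic curves for almost complex structures whose complex lines are Lagrangian. We show that every graded filling is Hamiltonian isotopic to a branched cover of the plane, and we connect two such covers by solving a family of Dirichlet problems.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Identify $T^*\C$ with $\C^2$, with base coordinate $x$ and fiber coordinate $p$, and write $\lambda=\re(p\,dx)$ and $\omega=d\lambda$. Recall that an exact Lagrangian \emph{filling} of a Legendrian link $\Lambda\subset S^3$ is a properly embedded Lagrangian surface $L\subset\C^2$ which agrees with the cone over $\Lambda$ outside a compact set, and on which the radial Liouville form $\lambda-\frac12d\re(px)$ has a compactly supported primitive. Fillings are considered up to compactly supported Hamiltonian isotopy.

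An immersed filling is \emph{strongly exact} if the primitive takes the same value on the two sheets at each double point. Dimitroglou Rizell, Ekholm and Tonkonog \cite{DET} developed a Floer theory for such immersions. If there is a single positive transverse double point, its two Lagrange surgeries with zero area parameter \cite[Section 2.2]{DET} are embedded fillings $L_p$ and $L_q$. We say that they are related by a \emph{mutation}. This operation is also known as Lagrangian disk surgery \cite{Yau}. The surgery formula of \cite{DET} shows that it changes counts of holomorphic disks by a cluster transformation, see also \cite{STW,PT}.

Mutation is the main source of inequivalent fillings, and it is natural to ask if it is the only one. In this paper we show that for positive braid closures it is.

\subsection{Mutations connect all fillings}
Let $\beta$ be a positive braid word on $N$ strands and let $\Delta$ be the half twist. Denote by $\Lambda_\beta\subset S^3$ the $(-1)$-closure of $\beta\Delta$, that is, the satellite of the standard Legendrian unknot with pattern $\beta\Delta\subset J^1S^1$. This class contains the rainbow closures of all positive braids, in particular the positive torus links and the links of plane curve singularities. A filling of $\Lambda_\beta$ is \emph{graded} if the Maslov potential which equals zero on all strands extends over it. For a knot this means that the Maslov class of the filling vanishes.

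\begin{thm}\label{t:main}
For every positive braid word $\beta$, any two graded fillings of $\Lambda_\beta$ are related by a finite sequence of mutations and Hamiltonian isotopies, through graded fillings.
\end{thm}

Theorem \ref{t:main} is proved in Section \ref{s:proofs}. The two surgeries at a double point are smoothly isotopic, so all graded fillings of $\Lambda_\beta$ are smoothly isotopic relative to their ends.

\begin{rmk}
Large families of fillings of these links were constructed in \cite{EHK,STWZ,CZ,CG24}, and there are usually infinitely many \cite{CG22}. The classification results that we know of in the literature concern the unknot, by Eliashberg--Polterovich \cite{EP96}, and the Hopf link, by Thomson \cite{Th}; see also \cite{DR}. We use Thomson's theorem near a double point.
\end{rmk}

\begin{rmk}
If $\Lambda_\beta$ is a knot and a rainbow closure, every orientable filling $L$ is graded. Indeed, all Reeb chords have degree $0$ or $1$ and the Maslov class $\mu$ of $L$ is even. Hence the rigid disks which define the augmentation of $L$ have boundary classes in $\ker\mu$, and twisting a local system by $z^{\mu}$ does not change the augmentation. Distinct local systems give distinct augmentations \cite[Proposition 1.2]{GR}, so $\mu=0$.
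\end{rmk}

\subsection{Cluster charts}
The braid variety $X(\beta)$ is a framed moduli space of sheaves, or of augmentations, associated to $\Lambda_\beta$. Its coordinate ring is a cluster algebra \cite{CGGLSS}. Each graded filling $L$ determines an open algebraic torus $T_L\subset X(\beta)$, see Section \ref{s:flags}. Casals conjectured that fillings are classified by the seeds of this cluster algebra, see \cite[Conjecture A]{Ca} and \cite{CG24}. This requires that every filling gives a seed, that every seed occurs, and that the seed determines the filling. We prove the first of these statements.

\begin{thm}\label{t:cluster}
For every positive braid word $\beta$ and every graded filling $L$ of $\Lambda_\beta$, the torus $T_L$ is a cluster chart of $X(\beta)$.
\end{thm}

The second statement was proved by Casals--Gao \cite{CG24} for rainbow closures. For these links the charts of graded fillings are therefore exactly the cluster charts. We do not prove the third statement, see Section \ref{s:outlook}.

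\subsection{Fillings as holomorphic curves}
The link $\Lambda_\beta$ has a representative whose cone is an $N$-sheeted graph over $\C\setminus\{0\}$, see Section \ref{ss:model}. The first step in the proof of Theorem \ref{t:main} removes all folds from the projection of a filling to the base.

\begin{thm}\label{t:cover}
Every graded filling of this representative is Hamiltonian isotopic to a filling $L$ for which $x\colon L\to\C$ is an $N$-fold branched cover, and which is a complex curve near each ramification point.
\end{thm}

After a small perturbation, such a filling is the Lagrangian projection of a Legendrian weave in the sense of Casals--Zaslow \cite{CZ}. Theorem \ref{t:cover} is proved in Section \ref{s:planes}, using a foliation of $\C^2$ by Lagrangian planes that are holomorphic for an almost complex structure adapted to the filling. No taming symplectic form is given, and the main point is to bound the area of the planes.

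The multi-valued primitive $f$ of a branched cover as above solves an equation $\lap f=2\psi(x,df)$, where $\lap$ is the Laplacian and $\psi$ is a function on $\C^2$. Given two fillings, we join their functions $\psi$ by a generic path and follow the solution of the Dirichlet problem. In Section \ref{s:dirichlet} we show that the only possible degeneration is a strongly exact immersion with one double point. In Section \ref{s:node} we show that the solution continues past it, changing at most by a mutation. A uniqueness theorem in Section \ref{s:flags} shows that we arrive at the second filling.

\begin{rmk}
Several ideas used here come from elsewhere. The view of elliptic equations for Lagrangian surfaces as Cauchy--Riemann equations is classical, see \cite{Gr,La}, and hyperk\"ahler rotation was applied to Lagrangian knots in \cite{EP93}. The relation between spectral curves, fillings and wall-crossing is studied in \cite{GMN,STWZ,CN}. Our uniqueness theorem follows the principle of Thomas--Yau \cite{TY}, in a form suggested by the harmonic maps to buildings of \cite{KNPS}.
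\end{rmk}

\section{Foliations by Lagrangian planes}\label{s:planes}

In this section we construct holomorphic foliations for almost complex structures whose complex lines are Lagrangian. We then use them to prove Theorem \ref{t:cover}.

\subsection{Anti-invariant almost complex structures}\label{ss:anti}
Call an almost complex structure $I$ on $\C^2$ \emph{anti-invariant} if $\omega(Iv,Iw)=-\omega(v,w)$. Equivalently, $\omega$ is the real part of a $(2,0)$-form $\omega+i\rho$. The complex lines are the planes on which both $\omega$ and $\rho$ vanish. In particular, $I$-holomorphic curves are Lagrangian.

The structure $I$ is determined by $\rho$, which can be any $2$-form with $\rho\wedge\omega=0$ and $\rho^2=\omega^2$. The wedge pairing on $\omega^\perp$ has signature $(2,3)$, so the anti-invariant structures at a point form a space $\mathscr I\cong S^1\times\R^3$. Those for which a given oriented Lagrangian plane is a complex line form one of the two components of the intersection of $\mathscr I$ with a null hyperplane, and this component is contractible. The resulting homotopy class of maps from the oriented Lagrangian Grassmannian to $\mathscr I$ has homotopy fiber $\CP^1$, so it is an isomorphism on $\pi_1$.

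For a real function $\psi$ on $\C^2$, let $I_\psi$ be the structure whose $(1,0)$-forms are
\[
dx,\qquad dp-\psi\,d\bar x.
\]
It is anti-invariant since $d\bar x\wedge dx$ is imaginary, and $I_0$ is the standard structure. The projection $x$ is $I_\psi$-holomorphic. The graph $p=2\del_xf$ of $df$ is $I_\psi$-holomorphic if and only if $\lap f=2\psi(x,p)$.

\subsection{The area bound}
Suppose that $I$ is anti-invariant and equals $I_0$ outside a compact subset of $\{|x|<R,\ |p|<R\}$. Extend $I$ to $\CP^1\times\CP^1$ by the standard structure.

\begin{thm}\label{t:foliation}
The $I$-holomorphic spheres in the class of $\{b\}\times\CP^1$ are the fibers of a smooth fibration of $\CP^1\times\CP^1$.
\end{thm}

\begin{proof}
The spheres $\{x=c\}$ and $\{p=c\}$ with $R\le|c|\le\infty$ are holomorphic. By positivity of intersections and the adjunction formula, spheres in the given class are embedded and pairwise disjoint, and each meets $\{p=c\}$ once for $|c|\ge R$. Their normal bundles are trivial, so they are automatically regular, and a non-zero first order deformation of such a sphere is nowhere tangent to it \cite{HLS}. None of this requires a taming form.

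Let $U\subset\CP^1$ be the set of $b$ for which there is such a sphere $F_b$ through $(b,\infty)$. It is open and contains $\{|b|\ge R\}$, and the spheres $F_b$ foliate an open set smoothly. We must show that $U=\CP^1$.

Choose a $2$-form $\sigma$ which is positive on $I$-complex lines and closed outside a compact subset of $\{|x|<R,\ |p|<R\}$. Put $A(b)=\int_{F_b}\sigma$.

\emph{Step 1: $A(b)\to\infty$ as $b\to\del U$.} Otherwise Gromov compactness for curves of bounded area \cite[1.5.B]{Gr} gives a connected nodal limit. Its components have non-negative intersection numbers with $\{x=\infty\}$ and $\{p=\infty\}$. So one component is in the given class and the others are null-homologous. A non-constant null-homologous component cannot meet the first one, by positivity of intersections. Hence there are none, and the limit of $b$ lies in $U$.

\emph{Step 2: the variation near infinity.} Let $U'=U\cap\{|b|<R\}$. For $b\in U'$, the part of $F_b$ over $|p|>R$ is the graph $x=h_b(p)$ of a holomorphic function with $|h_b|<R$ and $h_b(\infty)=b$. For $v\in\C\setminus\{0\}$ let $\xi_v$ be the derivative of $h_b$ with respect to $b$ in the direction $v$. It is holomorphic and nowhere zero, and $\xi_v(\infty)=v$.

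It follows that $\xi_i/\xi_1$ is never real, so it takes values in the upper half-plane. By the Schwarz lemma, its values on $|p|\ge2R$ lie in a fixed compact subset of that half-plane. For such $p$, the Jacobian of $b\mapsto h_b(p)$ is therefore at least a fixed multiple of $|\xi_1|^2+|\xi_i|^2$. This map is injective, with image in $\{|x|<R\}$. Thus $\int_{U'}|\xi_v(p)|^2$ is bounded uniformly in $|p|\ge2R$, for $v=1,i$. By the Cauchy formula,
\[
M_v(b)=\sup_{|p|\ge3R}|\xi_v(p)|
\]
belongs to $L^2(U')$. The harmonic function $\log(M_v/|\xi_v|)$ is non-negative on $|p|\ge3R$ and equals $\log M_v$ at infinity. Harnack's inequality gives
\begin{equation}\label{e:harnack}
|\xi_v(p)|\le M_v(b)^{1/2}\qquad\text{for }|p|=9R.
\end{equation}

\emph{Step 3: the variation of area.} Let $V$ be the variation field of $F_b$ in the direction $v$. The planes $F_b\cap\C^2$ are Lagrangian, so $\iota_V\omega$ restricts to an exact form $dH$ on $F_b\cap\C^2$. As $V$ is nowhere tangent to $F_b$, the function $H$ has no critical points. Its extrema on the disk $F_b\cap\{|p|\le9R\}$ are thus attained on the boundary. After adding a constant, \eqref{e:harnack} gives $|H|\le CM_v^{1/2}$ on this disk.

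Wedge product with $\omega$ is an isomorphism from $1$-forms to $3$-forms. Hence $d\sigma=\omega\wedge\kappa$, where $\kappa$ is supported in $\{|x|<R,\ |p|<R\}$. Since $\omega$ vanishes on $F_b$,
\[
\del_vA=\int_{F_b}\iota_V(\omega\wedge\kappa)=\int_{F_b}dH\wedge\kappa=-\int_{F_b}H\,d\kappa .
\]
On complex lines $|d\kappa|\le C\sigma$. We conclude that
\[
|\del_v\log A|\le C'M_v^{1/2}\ \in\ L^4(U').
\]

For large $T$, extend $\min(\log A,T)$ by the value $T$ outside $U$. By Step 1 this function is locally Lipschitz on $\C$. It is constant and independent of $T$ on $|b|\ge R$, and its gradient is bounded in $L^4$ independently of $T$. By Morrey's inequality it is bounded independently of $T$. So $U=\CP^1$.
\end{proof}

\subsection{A model for the link}\label{ss:model}
Write $x=re^{i\theta}$. The front of a Legendrian braid in $J^1S^1$ is the graph of an $N$-valued function $g(\theta)$, with local branches $g_1,\dots,g_N$.

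\begin{lem}\label{l:model}
The closed braid $\beta\Delta$ has a front without triple points such that each difference $a=g_i-g_j$, $i\neq j$, satisfies
\begin{equation}\label{e:max}
a'=0\quad\Longrightarrow\quad a\,a''<0.
\end{equation}
\end{lem}

\begin{proof}
Choose functions $w_1,\dots,w_N$ on $[0,2\pi]$ whose graphs cross transversely and form $\beta$. Take them locally constant outside $[1,2]$, with values there forming the set $\{k-\frac{N+1}2:1\le k\le N\}$. Choose $m>0$ on $(0,2\pi)$, symmetric about $\pi$, proportional to $\theta$ near $0$, with $(\log m)''<0$ everywhere and $(\log m)'$ very large on $[1,2]$. The functions $g_i=mw_i$ close up smoothly, and all strands cross at $\theta=0$.

The zeros of $a=m\delta$, where $\delta=w_i-w_j$, are simple. At a critical point of $a$ we have $\delta'/\delta=-(\log m)'$. If the point lies outside $[1,2]$, then $(\log|a|)''=(\log m)''<0$. If it lies in $[1,2]$, it is very close to a simple zero of $\delta$. Then $(\delta'/\delta)'=\delta''/\delta-(\delta'/\delta)^2<0$, and again $(\log|a|)''<0$. This proves \eqref{e:max}, which is an open condition. A small perturbation splits the crossing at $\theta=0$ into a half twist.
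\end{proof}

Fix such a $g$, and let $K$ be the graph of $d(r^2g)$ over $\C\setminus\{0\}$. It is the cone over a representative of $\Lambda_\beta$, which we use from now on. This is no restriction, since a Legendrian isotopy induces a bijection on classes of fillings which respects gradings and mutations. A filling is now a Lagrangian which equals $K$ at infinity, and on which $\lambda$ has a primitive equal to $r^2g$ at infinity. Recall that a smooth compactly supported family of fillings is induced by a Hamiltonian isotopy.

\subsection{Fillings are branched covers}

\begin{proof}[Proof of Theorem \ref{t:cover}]
By scaling, we may assume that the filling $L$ equals $K$ over $|x|\ge\frac13$.

\emph{Step 1: an adapted structure.} Choose a compactly supported $\psi$ which equals $\frac12\lap(r^2g)$ on $K\cap\{\frac13\le|x|\le1\}$. Put $I=I_\psi$ near $\{|x|\ge\frac12\}$, and $I=I_0$ for large $|p|$. The grading orients $L$. By Section \ref{ss:anti} we can extend $I$ along $L\cap\{|x|\le\frac12\}$ so that $L$ is holomorphic there. As $\mathscr I\simeq S^1$, the only obstruction to extending $I$ over $\C^2$ is the relative Maslov class of $L$, taken with respect to the potential that vanishes on planes transverse to the fibers. This class is zero because $L$ is graded.

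Apply Theorem \ref{t:foliation} to the extension. The leaf $F_b$ is $\{x=b\}$ whenever $|b|\ge\frac12$.

\emph{Step 2: straightening the foliation.} Since the leaves are Lagrangian planes, $h_b=b+2\del_pk_b$ for real functions $k_b$ on $|p|>R$, which we normalize by $k_b(2R)=0$. The functions $k_b$ and $\del_bk_b$ are $O(\log|p|)$, and their $p$-derivatives are $O(1/|p|)$, uniformly in $b$. Multiply $k_b$ by a cut-off function $\chi(|p|/T)$. Over $|p|\ge T$ the new maps $b\mapsto x$ are $O(T^{-1}\log T)$-close to the identity in $C^1$. For large $T$ we obtain a fibration $\pi\colon\C^2\to\C$ by Lagrangian planes which are still $I$-holomorphic near $L\cap\{|x|\le1\}$. We have $\pi=x$ where $|x|\ge\frac12$ or $|p|$ is large.

The Hamiltonian flows of the components of $\pi$ define an $\R^2$-action which is free and transitive on each fiber. Together with the Lagrangian section $\{p=p_0\}$, for large $p_0$, this action defines a symplectomorphism $\Psi$ with $x\circ\Psi=\pi$. It is the identity where $|x|\ge\frac12$ or $|p|$ is large, so it is Hamiltonian with compact support by \cite{Gr}. Replace $L$ by $\Psi(L)$ and $I$ by $\Psi_*I$. Over $|x|\le1$ both $L$ and the fibers of $x$ are now holomorphic near $L$. Thus $L$ is either transverse or tangent to the fiber at each point.

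\emph{Step 3: the tangencies.} Near a tangency $(x_0,p_0)$, write $L$ as $x=x_0+2\del_pG$, where $G$ vanishes to order three or more at $p_0$. Both $G$ and $0$ solve the elliptic equation which says that $\rho$ vanishes on the graph. So $G$ solves a linear elliptic equation. It does not vanish identically, by unique continuation, as no component of $L$ lies in a fiber. By \cite{HW}, its leading Taylor term is a harmonic polynomial of some degree $n+1\ge3$, for some conformal structure on the fiber.

The Hessian of this polynomial is non-degenerate away from $p_0$ and is homogeneous of degree $n-1$. Tangencies are therefore isolated, and we can cut off the higher order terms of $G$ near $p_0$ without creating new critical points of $x|_L$. By adding small linear functions to $G$, also cut off, we make the critical values distinct. Finally, apply the cotangent lift of an isotopy of the base which is affine near each critical value and makes the conformal structure there standard. Then $L$ has the form $x=x_0+c(p-p_0)^n$ near each critical point. All these deformations are exact and supported over $|x|<\frac12$.
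\end{proof}

\section{A Dirichlet problem for branched covers}\label{s:dirichlet}

This section studies $I_\psi$-holomorphic curves over the closed unit disk $D$ with boundary values $g$. Throughout, $\psi$ is a smooth compactly supported real function on $D\times\C$. Convergence $\psi_n\to\psi$ means smooth convergence with supports in a common compact set.

\subsection{Solutions and their fillings}
Let $B\to\del D$ be the $N$-fold cover on which $g$ is single-valued. A \emph{$\psi$-curve} is a smooth map $u=(x,p)\colon S\to D\times\C$, injective on $\del S$, where $x\colon S\to D$ is a holomorphic branched cover extending $B\to\del D$ and
\begin{equation}\label{e:cr}
\db p=\psi(x,p)\,d\bar x .
\end{equation}
The surface $S$ may be disconnected, but each component has boundary. The form $\alpha=u^*\lambda$ is closed. Away from the branch values there are $N$ local sheets $p_i=2\del_xf_i$, with
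\begin{equation}\label{e:lap}
\lap f_i=2\psi(x,p_i).
\end{equation}

We will often use the similarity principle. A continuous function $q$ which satisfies $|\db q|\le M|q|$ off a finite set has the form $e^wq_0$, where $q_0$ is holomorphic and the $C^{1/2}$-norm of $w$ is bounded in terms of $M$. This applies to products of differences $p_i-p_j$, in particular to the discriminant $\prod_{i\ne j}(p_i-p_j)$. So $u$ is an embedding off a finite set. We identify the curve with its image $C$.

\begin{dfn}
A $\psi$-curve is a \emph{solution} if the following hold.
\begin{itemize}
\item[(S1)] $\alpha=df$, where $f=g$ on $\del S$.
\item[(S2)] $\del_r(f_i-f_j)>0$ at each point of $\del D$ where $g_i>g_j$ and $g_i'=g_j'$.
\item[(S3)] $f(z)=f(z')$ whenever $u(z)=u(z')$.
\end{itemize}
A solution is \emph{smooth} if $u$ is an embedding. It is \emph{nodal} if $u$ is an immersion with exactly one double point, which is transverse, and at which neither branch is ramified.
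\end{dfn}

A smooth or nodal solution $C$ determines a filling $\widehat C$, embedded or strongly exact immersed, as follows. In a thin collar of $\del D$, replace $f$ by $r^2g+\chi(r)(f-r^2g)$, where $\chi$ decreases from $1$ to $0$ and $|(1-r)\chi'|$ is small. Then extend by $K$. No double points are created. Indeed, away from the points in (S2) the $\theta$-derivative of a difference of sheets is non-zero, and near them the $r$-derivative is, up to a small error, a convex combination of two positive numbers.

The class of $\widehat C$ does not depend on $\chi$ and is constant in families of smooth solutions. The filling $\widehat C$ is graded, since it is transverse to the fibers off a finite set.

Conversely, let $L$ be a filling produced by the proof of Theorem \ref{t:cover}. The function $\frac12\lap f$ on $L$ vanishes near the ramification points, so it extends to a smooth $\psi$. Thus every graded filling is Hamiltonian isotopic to $\widehat C$ for a smooth solution $C$, for some $\psi$.

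\subsection{The linearized equation}
Consider a first order variation $(\dot\psi,V,\dot f)$ of a $\psi$-curve satisfying (S1), where $V=(\dot x,\dot p)$ and $\dot x=0$ near $\del S$. The function $H=\dot f-\lambda(V)$ vanishes on $\del S$, and
\begin{equation}\label{e:dH}
dH=\re(\dot p\,dx-\dot x\,dp).
\end{equation}
On the unramified locus, $H$ is the variation of $f$ at fixed $x$. Linearizing \eqref{e:lap} gives
\begin{equation}\label{e:lin}
\LL H:=d{*}dH+dH\wedge\tau=2\dot\psi(u)\,x^*\vol,
\end{equation}
where $\tau$ is the pullback by $u$ of a smooth $1$-form made from the fiber derivatives of $\psi$. By continuity \eqref{e:lin} holds on all of $S$. The operator $\LL$ is elliptic and has no term of order zero. By the maximum principle its Dirichlet problem is uniquely solvable.

\begin{lem}\label{l:ift}
Let $u$ be an immersed $\psi$-curve and let $\zeta$ be a closed $1$-form on $S$. For $(\psi',s)$ near $(\psi,0)$ there is a unique nearby $\psi'$-curve whose form $\alpha'$ satisfies $\alpha'=\alpha+s\zeta+dk$ for some $k$ vanishing on $\del S$. It depends smoothly on $(\psi',s)$.
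\end{lem}

\begin{proof}
Use a Weinstein neighborhood of $u$ which is given by fiberwise translation near $\del S$. The nearby Lagrangian immersions with the required $\alpha'$ are the graphs of $s\zeta+dH$ with $H|_{\del S}=0$. Such a graph is holomorphic when the form $\rho$ of $I_{\psi'}$ vanishes on it. The linearization of this equation in $H$ is $\pm\LL$, and the implicit function theorem applies.
\end{proof}

\begin{lem}\label{l:jets}
Let $u$ be a $\psi$-curve and $Z\subset S\setminus\del S$ a finite set. Every germ along $Z$ of a function with $\LL H=0$ extends to a function that vanishes on $\del S$ and satisfies \eqref{e:lin} for some $\dot\psi$ supported near $u(S)$. The value, the differential and the trace-free Hessian of the germ can be prescribed at each point of $Z$.
\end{lem}

\begin{proof}
Cut off the germ in small punctured disks around $Z$. Then $\LL H$ is supported where $u$ is an embedding and $x$ is unramified, so it determines a suitable $\dot\psi$. For the last claim, rescale a small disk. The operator becomes a small perturbation of the Laplacian, and harmonic polynomials perturb to solutions.
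\end{proof}

\subsection{Compactness}

\begin{lem}\label{l:bound}
On a $\psi$-curve satisfying \textup{(S1)}, $|p|$ is bounded in terms of $g$, $\sup|\psi|$ and the support of $\psi$.
\end{lem}

\begin{proof}
Suppose that $\psi=0$ for $|p|\ge R-1$. The maximum principle on $S$, applied to $\pm f+|x|^2\sup|\psi|$, bounds $|f|$. Multiplying \eqref{e:lap} by $\chi^2f$ and integrating by parts on $S$ gives
\[
\int_D\chi^2\sum_i|p_i|^2\le C\int_D(\chi^2+|\nabla\chi|^2)
\]
for any cut-off function $\chi$ on the open disk. The function $\max(R,|p_1|,\dots,|p_N|)$ is subharmonic, because $p$ is holomorphic where $|p|>R-1$. The mean value inequality now gives
\begin{equation}\label{e:interior}
|p|\le C/(1-r).
\end{equation}

The function $\phi=\max(R,|\re xp_1|,\dots,|\re xp_N|)$ is subharmonic for the same reason. On $\del D$ we have $\im xp_i=-g_i'$. Where $|p_i|>R-1$, the Cauchy--Riemann equations turn this into $\del_r\re xp_i=-g_i''$. Extend $\phi$ by reflection in $\del D$ and add $|\log r|\sup|g''|$. The result is a non-negative subharmonic function on $\frac12<r<2$. By \eqref{e:interior}, the integral of its square root is bounded. The mean value inequality with exponent $\frac12$ \cite[Theorem 4.1]{HL} bounds it on $\del D$. So $|p|$ is bounded on $\del S$, and then on $S$ by the maximum principle.
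\end{proof}

\begin{lem}\label{l:limit}
Let $\psi_n\to\psi$, and let $C_n$ be $\psi_n$-curves which over a collar of $\del D$ converge smoothly to an embedded unramified cover. Then a subsequence converges to a $\psi$-curve $C$ in the Hausdorff metric, and smoothly away from the singular points of $C$. If the $C_n$ are smooth solutions, then $C$ satisfies \textup{(S1)} and \textup{(S3)}.
\end{lem}

\begin{proof}
The maximum principle bounds $|p|$. The number of zeros of the discriminant is bounded by its winding number along $\del D$, so we may assume that the branch values converge. Away from their limits the sheets subconverge smoothly, by elliptic estimates for \eqref{e:cr}. Complete the limiting cover to a branched cover $S$. The bounded function $p$ extends over $S$ as a smooth solution of \eqref{e:cr}.

The elementary symmetric functions of the $p_i$ have bounded $\db$-derivatives and are thus equicontinuous, which gives Hausdorff convergence. Near a smooth point of $C$, each $C_n$ has intersection number one with the disks of a transverse holomorphic family. So it is a graph there and converges smoothly.

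Suppose that the $C_n$ are smooth solutions. Property (S1) passes to the limit. The ordered values of $f$ on $C_n$ are uniformly Lipschitz functions on $D$. If $u(z)=u(z')$ and $f(z)\ne f(z')$, then over a small disk around $x(z)$ the sheets of $C_n$ with values near $f(z)$ and those with values near $f(z')$ form two separate branched covers. Consider $\prod(p_i-p_j)$, with $i$ in the first group and $j$ in the second. For $C_n$ it has no zeros, so its winding number is zero. For $C$ it has an isolated zero, so its winding number is positive by the similarity principle. This is a contradiction.
\end{proof}

\begin{prp}\label{p:compact}
If $\psi_n\to\psi$ and $C_n$ is a smooth solution for $\psi_n$, then a subsequence converges, as in Lemma \ref{l:limit}, to a solution for $\psi$.
\end{prp}

\begin{proof}
We first show that branch values do not approach a point $x_0\in\del D$. By Lemma \ref{l:bound} the ordered values of $f$ are uniformly Lipschitz. Over a fixed neighborhood of $x_0$ the sheets therefore split into groups according to the values $g_i(x_0)$. Each group has one or two sheets, since the front of $g$ has no triple points.

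For a group of two, put $q=x^2(p_1-p_2)^2$. On $\del D$ we have $\im x(p_1-p_2)=g_2'-g_1'$, which is non-zero at $x_0$. So on an arc around $x_0$ the values of $q$ lie in a fixed compact subset of $\C\setminus[0,\infty)$. Write $q=e^wq_0$ with $w(x_0)=0$. On a shorter arc, independent of $n$, the values of $q_0$ lie in a fixed compact set $Q\subset\C\setminus[0,\infty)$. By Runge's theorem there is a polynomial $P$ with $P(0)=1$ and $|P|\le\frac12$ on $Q$. The holomorphic functions $P(q_0)$ are uniformly bounded, so the two-constants theorem gives $|P(q_0)|<1$ on a fixed neighborhood of $x_0$. Hence $q$ has no zeros there.

The curves are thus unramified over a fixed collar, and there they subconverge smoothly by boundary estimates for \eqref{e:lap}.

We next check (S2) for the limit. Let $a=f_i-f_j$, and suppose that $\del_ra=0$ at a point as in (S2). Then $da=0$ at this point, so $\lap a=0$ there by \eqref{e:lap}. By \eqref{e:max}, $a_{\theta\theta}<0$. So the Hessian $E$ of $a$ in the coordinates $(r,\theta)$ has negative determinant. For $C_n$ the corresponding difference $a_n$ has gradient $(\epsilon_n,0)$ at the same point, with $\epsilon_n>0$ and $\epsilon_n\to0$. Extend the $a_n$ across $\del D$ so that they still converge smoothly. Then $a_n$ has a critical point at
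\[
r=1-\epsilon_n\Big(\frac{a_{\theta\theta}}{\det E}+o(1)\Big)<1 .
\]
This is a double point of $C_n$, a contradiction. So (S2) holds, and the limit is embedded near the boundary. Now apply Lemma \ref{l:limit}.
\end{proof}

\subsection{Transversality}\label{ss:tv}
Fix $R_1>0$. Let $\PP$ be a separable Banach space of smooth functions supported in $\{|p|\le R_1\}$ whose closure contains all smooth functions supported in $\{|p|<R_1\}$. Floer's $C^\varepsilon$-spaces have this property, and can be chosen to contain finitely many given functions. We say that a subset of $\PP$ has \emph{codimension $k$} if it is covered by the images of countably many smooth Fredholm maps of index at most $-k$, defined on separable Banach manifolds.

\begin{prp}\label{p:tv}
Consider solutions contained in $\{|p|<R_1\}$. The set of $\psi\in\PP$ which admit a nodal solution has codimension $1$. The set of $\psi$ which admit a solution that is neither smooth nor nodal has codimension $2$.
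\end{prp}

\begin{proof}
By separability it suffices to work near one solution $u$. By density of $\PP$, we may use Lemma \ref{l:jets} to show that finitely many linear conditions are independent.

\emph{Immersed solutions.} By Lemma \ref{l:ift}, the nearby immersed curves satisfying (S1) are parameterized by $\psi$. A transverse intersection $u(z)=u(z')$ persists, and the derivative of $f(z)-f(z')$ is $H(z)-H(z')$. By Lemma \ref{l:jets}, (S3) imposes one transverse equation for one such pair, and two independent equations for two different pairs.

Suppose that a branch of a transverse double point is ramified. Write it as the graph of $dG$ over the fiber. The vanishing of the trace-free Hessian of $G$ at the double point gives two equations. They are independent, as one sees by varying the $2$-jet of $H$ while keeping its $1$-jet zero.

If two branches are tangent, write them in a Darboux chart as graphs of $dk_1$ and $dk_2$. At a tangency, the differential and the trace-free Hessian of $k_1-k_2$ vanish. By Lemma \ref{l:jets} these are four independent equations on $\psi$ and a point of the plane. This gives codimension $2$.

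\emph{Non-immersed solutions.} Let $z_1,\dots,z_m$ be the ramification points of $x$. Suppose that $du$ vanishes exactly at $z_1,\dots,z_c$, where $c\ge1$. Nearby covers with the same ramification profile form a family $x_e\colon S\to D$, for small $e\in\C^m$, with $x_e=x+e_i$ near $z_i$ and $x_e=x$ near $\del S$. Regard \eqref{e:cr} as an equation for $(\psi,e,p)$ in a H\"older space. Condition (S1) consists of the boundary condition $\im xp=-g'$ and finitely many conditions on integrals of $\alpha$. For fixed $\psi$ this is a Fredholm problem. By Lyapunov--Schmidt reduction, its zero set lies in a Banach manifold $\mathscr N$ whose tangent space at $u$ is the space of solutions of the linearized problem.

We claim that $\mathscr N\to\PP$ has index at most $0$. If $\dot\psi=0$ then $H=0$. By \eqref{e:dH}, $\dot e_i=0$ for $i>c$, since there $dx=0$ and $dp$ is a non-zero complex linear form. If also $\dot e_1=\dots=\dot e_c=0$, then \eqref{e:dH} gives $\dot p=0$. So the kernel has dimension at most $2c$. On the other hand, \eqref{e:dH} shows that $dH(z_i)=0$ for $i\le c$ on the whole tangent space. Since $H$ is determined by $\dot\psi$, these are $2c$ conditions on $\dot\psi$, and they are independent by Lemma \ref{l:jets}. This proves the claim.

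Finally, $\del p(z_1)\colon\mathscr N\to\C$ is a submersion at $u$. To see this, take $\dot e=0$ and a local solution $\dot p$ of the linearization of \eqref{e:cr}, with $\dot p(z_1)=0$ and prescribed $\del\dot p(z_1)$. Extend a primitive of $\re(\dot p\,dx)$ by Lemma \ref{l:jets}, using the zero germ at the other ramification points. The same holds at $z_2,\dots,z_c$. Every nearby non-immersed curve with this profile lies in one of the sets $\{\del p(z_i)=0\}$, $i\le c$, and these map to $\PP$ with index at most $-2$.
\end{proof}

\section{Crossing a double point}\label{s:node}

In this section $C$ is a nodal solution for $\psi_*$. We identify the smooth solutions near $C$, and show that solutions exist for all $\psi$ near $\psi_*$.

\subsection{Curves near a nodal solution}\label{ss:near}
Let $W=D'\times D''$ be a small bidisk around the double point $(x_0,p_0)$, in which $C$ consists of two graphs over $D'$. Fix a small $\eta>0$. We call a $\psi$-curve \emph{nearby} if $\psi$ is close to $\psi_*$, the restriction $\alpha|_{\del S}$ is $C^\infty$-close to $dg$, and the Hausdorff distance from the curve to $C$ is at most $\eta$.

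Over a collar of $\del D$ the sheets of a nearby curve are separated, so boundary estimates apply. By Lemma \ref{l:limit}, a sequence of nearby curves has a convergent subsequence if $\psi$ and $\alpha|_{\del S}$ converge. It also follows that, for small $\eta$, a nearby curve is a small graph over $C$ outside a small neighborhood of the double point.

Inside $W$ a nearby curve is a double cover of $D'$. By the similarity principle,
\begin{equation}\label{e:disc}
(p_1-p_2)^2=e^{w}(x-e_1)(x-e_2),
\end{equation}
where $e_1,e_2$ are close to $x_0$, and $e^w$ is uniformly close to the corresponding function for $C$. If $e_1\ne e_2$, the curve is embedded and meets $W$ in an annulus. If $e_1=e_2$, it meets $W$ in two graphs with one transverse intersection. Let $\delta$ be one of its two oriented circles over $\del D'$. In the second case $\int_\delta\alpha=0$.

Join a fixed point of $\del D'$ to the nearest $e_i$ by a straight segment. The two lifts of this segment form an arc that crosses $W$, which we call \emph{short}. A nearby curve is a solution if and only if $\alpha|_{\del S}=dg$ and
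\begin{equation}\label{e:periods}
\int_\gamma\alpha=\int_{\del\gamma}g
\end{equation}
holds for all loops and proper arcs $\gamma$ outside the interior of $W$, and for one proper arc which crosses $W$ along a short arc. This criterion covers both smooth and nodal curves, and it is preserved under limits.

\subsection{Nearby smooth solutions are surgeries}
Thomson \cite{Th} proved that the standard Legendrian Hopf link has exactly two oriented embedded exact fillings in the ball, up to compactly supported Hamiltonian isotopy. These are the two fillings distinguished in \cite{EHK}, that is, the two zero-area surgeries on a pair of transverse planes \cite[Section 4.1]{DET}.

\begin{lem}\label{l:surgery}
If $\eta$ is small and $C'$ is a nearby smooth solution, then $\widehat{C'}$ is Hamiltonian isotopic to one of the two zero-area surgeries on $\widehat C$.
\end{lem}

\begin{proof}
Take a Darboux ball in which $C$ is a pair of linear planes. Outside a smaller ball, $C'$ is the graph over $C$ of a closed form. By (S1) this form is $dH$ with $H|_{\del S}=0$. The function $H$ is small, since every component of $S$ has boundary. Cutting off $H$ between the two balls is an exact isotopy, after which the filling and its primitive agree with those of $\widehat C$ outside the Darboux ball. By (S3) for $C$, the annulus inside the ball is an exact filling of the Hopf link, with the same constant value of the primitive at both ends. Now apply Thomson's theorem.
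\end{proof}

\subsection{Existence on both sides}
We continue a solution past $C$ by giving up exactness for a while. A non-zero period on $\delta$ prevents the annulus from pinching.

\begin{prp}\label{p:cross}
Suppose that $C$ is a limit of smooth solutions $C_n$ for functions $\psi_n\to\psi_*$ in $\PP$. Then for each small $\eta$, every $\psi\in\PP$ sufficiently close to $\psi_*$ has a solution within distance $\eta$ of $C$.
\end{prp}

\begin{proof}
If there are smooth solutions for $\psi_*$ arbitrarily close to $C$, the claim follows from Lemma \ref{l:ift}. Assume that there are none. The uniqueness in Lemma \ref{l:ift} shows that $C$ is isolated among nodal solutions for $\psi_*$. So for small $\eta$ it is the only solution for $\psi_*$ within distance $\eta$. By compactness, there is a ball $O\subset\PP$ around $\psi_*$ such that no solution for any $\psi\in O$ has distance exactly $\eta$ from $C$.

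Fix $\psi\in O$, and fix $n$ such that $\psi_n\in O$ and $C_n$ has distance less than $\eta$ from $C$. The circle $\delta\subset C_n$ meets some proper arc exactly once, so there is a closed form $\zeta$ on $C_n$ with $\int_\delta\zeta=1$. Let $s_0>0$ be small. We follow a path of nearby embedded curves, starting at $C_n$ and identified with $C_n$ by continuity, which satisfy
\begin{equation}\label{e:twisted}
\alpha=s\zeta+df,\qquad f|_{\del S}=g.
\end{equation}
First increase $s$ from $0$ to $s_0$, using Lemma \ref{l:ift}. Then keep $s=s_0$ and move along the segment from $\psi_n$ to $\psi$. We stop if the distance from $C$ reaches $\eta$.

We need to control the identification with $C_n$. Outside $W$ it is given, up to isotopy, by the graphs over $C$. Inside $W$, let $Z$ be the integral of $p\,dx$ over the loop above the segment $[e_1,e_2]$, oriented to be homologous to $\delta$. By \eqref{e:disc},
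\[
Z=c\,(e_1-e_2)^2(1+\epsilon),
\]
where $c\ne0$ is a constant and $|\epsilon|<\frac12$ for small $\eta$. Since $\re Z=s\ge0$ along the path, the argument of $e_1-e_2$ stays in an interval of bounded length. A half turn of $e_1-e_2$ acts on the annulus by one Dehn twist. Thus a short arc of $C_n$ is carried to an arc which differs from a short arc by a bounded number of Dehn twists along $\delta$. The bound does not depend on $s_0$.

It follows that the path can be continued until it stops or reaches $\psi$. Indeed, a limit of curves on its second part has $\int_\delta\alpha=s_0\neq0$, so it is embedded and the convergence is smooth. Along a subsequence the number of twists is constant, so \eqref{e:twisted} holds in the limit, and Lemma \ref{l:ift} extends the path.

Let $C(s_0)$ be the last curve of the path. By \eqref{e:twisted} and the bound on twisting, it satisfies $\alpha|_{\del S}=dg$ and \eqref{e:periods} up to errors $O(s_0)$. As $s_0\to0$, a subsequence converges to a solution for some function on the segment, which lies in $O$. Its distance from $C$ is therefore less than $\eta$. So for small $s_0$ in this subsequence the path did not stop early, and the limit is a solution for $\psi$.
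\end{proof}

\section{Flags and uniqueness}\label{s:flags}

In this section we recall the charts $T_L$. We then use them to show that each $\psi$ has at most one smooth solution.

\subsection{Braid varieties and charts}
Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$. The braid variety $X(\beta)$ consists of the sequences $(F_0,\dots,F_\ell)$ of complete flags in $\C^N$ such that $F_0$ is the standard flag, $F_\ell$ is the opposite standard flag, and $F_{k-1}$ and $F_k$ differ exactly in the subspace of dimension $i_k$.

Without the condition on $F_\ell$, such sequences form an affine space. Those for which $F_\ell$ is transverse to $F_0$ form an open subset, isomorphic to the product of $X(\beta)$ with the group of unipotent upper triangular matrices. Hence $X(\beta)$, if non-empty, is a smooth irreducible affine variety with factorial coordinate ring.

We describe an increasing filtration $(V_t)_{t\in\R}$ of $\C^N$ by the function $\nu(v)=\min\{t:v\in V_t\}$ on non-zero vectors. A point of $X(\beta)$ assigns a flag to each arc of $\del D$ between crossings of $g$; along $\Delta$ we use coordinate flags. Together with the ordered values of $g$, these flags define a filtration $\nu_x$ for each $x\in\del D$.

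We use the following known results. Part (a) is sheaf quantization \cite{Gu,JT}, see also \cite[Section 2]{STWZ}. Part (b) is the description of the resulting sheaves by flags \cite[Section 5]{CZ}. Part (c) is the wall-crossing formula \cite{STW}, \cite[Section 7]{CZ}, whose Floer theoretic form is the surgery formula of \cite{DET}.

\begin{thm}\label{t:known}
Let $L$ be a graded filling of $\Lambda_\beta$.
\begin{itemize}
\item[(a)] The torus of rank one local systems on $L$, trivialized at one point of each of the $N$ strands, embeds as an open subset $T_L\subset X(\beta)$. This subset depends only on the Hamiltonian isotopy class of $L$.
\item[(b)] Suppose that $L$ is obtained from a branched cover of $D$ with primitive $f$, and that three values of $f$ coincide over only finitely many points. Then the filtrations on $\del D$ given by a point of $T_L$ extend to a continuous family $\nu_x$, $x\in D$, with jumps at $f_1(x),\dots,f_N(x)$. Near each point outside a finite set there is a basis $v_1,\dots,v_N$ such that
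\[
\nu_x\Big(\sum c_iv_i\Big)=\max\{f_i(x):c_i\ne0\}.
\]
\item[(c)] If $L$ and $L'$ are the two surgeries on $\widehat C$ for a nodal solution $C$, then $T_{L'}\setminus T_L$ is contained in one level set of the holonomy along the circle $\delta$.
\end{itemize}
\end{thm}

In (b) the flags depend only on the pattern of crossings of the sheets. This pattern is not changed by the modification in the collar that defines $\widehat C$, so (b) applies to the unmodified primitive $f$.

\subsection{Uniqueness of smooth solutions}

\begin{prp}\label{p:unique}
For each $\psi$ there is at most one smooth solution.
\end{prp}

\begin{proof}
Let $C$ and $C'$ be smooth solutions, with primitives $f$ and $f'$, and let $\epsilon>0$. Add to the primitives small generic functions which vanish near the boundary and are locally constant near the ramification points. Then three values coincide over only finitely many points. (Near a ramification point $x=x_0+z^n$, the primitive is an affine function of $x$ plus $\re(cz^{n+1})+O(|z|^{n+2})$ with $c\ne0$. No three roots of unity are collinear, so no three of these sheets meet over a punctured neighborhood of $x_0$.) We keep the notation $f,f'$ for the perturbed primitives. By \eqref{e:lap}, every local difference $w=f_j'-f_i$ satisfies
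\begin{equation}\label{e:diff}
|\lap w|\le M|\nabla w|+\epsilon,
\end{equation}
where $M$ depends only on $\psi$.

Since $X(\beta)$ is irreducible, the charts of the two fillings have a common point. Theorem \ref{t:known}(b) gives families $\nu_x$ and $\nu'_x$ that agree on $\del D$. Put
\[
\phi(x)=\max_{v\ne0}\big(\nu'_x(v)-\nu_x(v)\big).
\]
Each $\nu_x(v)$ is a continuous selection from the values $f_i(x)$, and similarly for $\nu'$. So $\phi$ is Lipschitz, and it vanishes on $\del D$. Near a point outside a finite set, the maximum is attained on one of the basis vectors $v_i$. There $\phi$ is the maximum of a fixed collection of differences $f'_j-f_i$.

Let $b=C_0\epsilon\,e^{(M+1)\re x}$, with $C_0=C_0(M)$ so large that $\lap b-M|\nabla b|\ge2\epsilon$. We claim that $\phi+b$ has no interior maximum. Suppose that it has one at $x_0$. Write $t=|x-x_0|$, and choose $l(t)$ with $l'=e^{Mt}/t$. Then $\lap l=M|\nabla l|$, and $l\to-\infty$ at $x_0$. For $\varrho>0$, the function $b_1=b-t^4+\varrho\,l$ satisfies
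\[
\lap b_1-M|\nabla b_1|>\epsilon
\]
on a punctured neighborhood of $x_0$ which is independent of $\varrho$ and avoids the finite set. For small $\varrho$, the function $\phi+b_1$ has a local maximum in this punctured neighborhood. So does $w+b_1$ for one of the differences $w$. At that point $\nabla w=-\nabla b_1$ and $\lap w\le-\lap b_1$, which contradicts \eqref{e:diff}.

Thus $\phi\le C_1\epsilon$ on $D$, with $C_1=C_1(M)$. The same holds with $C$ and $C'$ interchanged. Comparing dimensions in the two filtrations, we see that the ordered values of $f$ and $f'$ differ by at most $C_1\epsilon$. Letting $\epsilon$ and the perturbations tend to zero shows that $C$ and $C'$ have the same front. Hence $C=C'$.
\end{proof}

\section{Mutations and cluster charts}\label{s:proofs}

We now combine the results above to prove Theorems \ref{t:main} and \ref{t:cluster}.

\subsection{Proof of Theorem \ref{t:main}}
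By Theorem \ref{t:cover}, the two fillings are Hamiltonian isotopic to $\widehat C_0$ and $\widehat C_1$, where $C_0$ and $C_1$ are smooth solutions for some functions $\psi_0$ and $\psi_1$. By Lemma \ref{l:bound} we can choose $R_1$ so that $\{|p|\le R_1-2\}$ contains the supports of $\psi_0$ and $\psi_1$, and all solutions for all functions on the segment between them. Choose $\PP$ as in Section \ref{ss:tv}, containing $\psi_0$ and $\psi_1$.

Replace the segment by a nearby generic path $\psi_t$, $0\le t\le1$, moving the endpoints as well. By Lemma \ref{l:ift} the solutions $C_0$ and $C_1$ persist, and their fillings do not change class. By Proposition \ref{p:compact}, all smooth solutions along the new path lie in $\{|p|\le R_1-1\}$. By Proposition \ref{p:tv} and the Sard--Smale theorem, every solution along the path which lies in $\{|p|<R_1\}$ is smooth or nodal, and nodal ones occur only for a countable set of times in $(0,1)$.

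Let $E\subset[0,1]$ be the set of $t$ for which $\psi_t$ has a smooth solution whose filling is related to $\widehat C_0$ by Hamiltonian isotopies and finitely many mutations at nodal solutions. It contains $0$, and it is open by Lemma \ref{l:ift}. Put $t_*=\sup E$. Take such solutions at times in $E$ tending to $t_*$. By Proposition \ref{p:compact}, a subsequence converges to a solution $C$ for $\psi_{t_*}$.

Suppose that $C$ is nodal. Then $t_*<1$. By Proposition \ref{p:cross} there is a solution near $C$ at every time slightly larger than $t_*$, and we can choose this time so that the solution is smooth. By Lemma \ref{l:surgery}, its filling and the fillings of the late terms of the sequence are all surgeries on $\widehat C$. So they are Hamiltonian isotopic or related by one mutation. This contradicts the definition of $t_*$.

Hence $C$ is smooth, the convergence is smooth, and $t_*\in E$. Since $E$ is open, $t_*=1$. By Proposition \ref{p:unique}, $C=C_1$. \qed

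\subsection{Proof of Theorem \ref{t:cluster}}
If $\Lambda_\beta$ has a graded filling then $X=X(\beta)$ is non-empty. By \cite{CGGLSS}, $\C[X]$ is a cluster algebra with invertible frozen variables, and the chart of the filling given by a Demazure weave is a cluster chart. Recall that the chart of a seed is the locus where its cluster variables are non-zero. Distinct mutable cluster variables are irreducible and are not associates \cite{GLS}. As $\C[X]$ is factorial, they define distinct prime divisors.

\begin{lem}\label{l:adjacent}
Let $T\subset X$ be a cluster chart and $T'\subset X$ an open torus. If $T'\setminus T$ is contained in an irreducible hypersurface of $T'$, then $T'$ is either $T$ or the chart of a seed adjacent to that of $T$.
\end{lem}

\begin{proof}
Since $\C[X]$ is factorial, the complement of any open torus is a union of exactly $\dim X-\operatorname{rank}(\C[X]^*/\C^*)$ prime divisors. So two open tori are equal if one contains the other.

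Let $A_j$ be the cluster variables of $T$. If none of them vanishes on $T'$, then $T'=T$. Otherwise the hypothesis shows that exactly one of them, $A_i$, has zeros on $T'$. Write its exchange relation as $A_iA_i'=M_1+M_2$, where $M_1$ and $M_2$ are monomials in the other variables. Then $y=M_1/M_2$ is a unit on both $T$ and $T'$. It is not constant, since $A_i$ is not a unit on $X$.

In $T$, the set $\{y=-1\}$ equals $\{A_i'=0\}$ and is therefore irreducible. So $y$ is a primitive character of $T$, and it is not a proper power in the function field. It follows that $\{y=-1\}$ is irreducible in $T'$ as well. In $T'$ this set is the union of the zero sets of $A_i$ and $A_i'$, and the first is non-empty. Hence $A_i'$ has no zeros on $T'$. So $T'$ is contained in the chart of the seed mutated at $i$, and equals it.
\end{proof}

Let $L$ be a graded filling. By the proof of Theorem \ref{t:main}, it is obtained from the filling of a Demazure weave by mutations at nodal solutions. At each of them the circle $\delta$ meets a proper arc exactly once. So its holonomy is a primitive character, whose level sets are irreducible. By Theorem \ref{t:known}(c) and Lemma \ref{l:adjacent}, each mutation takes a cluster chart to a cluster chart. Thus $T_L$ is a cluster chart. \qed

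\section{Outlook}\label{s:outlook}

The results above give a connected graph, whose vertices are the classes of graded fillings of $\Lambda_\beta$ and whose edges are mutations, together with a map to the cluster exchange graph of $X(\beta)$. We have not shown that this map is injective. Two fillings with the same chart are joined by a sequence of mutations, and this sequence gives a closed path of seeds. What remains of the conjecture of Casals, for graded fillings of rainbow closures, is to show that such a sequence returns to the same Hamiltonian isotopy class. In the terms of this paper, one would like to join the two functions $\psi$ by a path along which the solution stays smooth.

The area bound in Theorem \ref{t:foliation} compares each leaf with a leaf on which the almost complex structure is standard. In the cotangent bundle of a closed surface there need not be such a leaf, and our argument does not address the nearby Lagrangian conjecture in that case.

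\end{document}
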